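\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{The $\mathfrak M_H(G)$-conjecture}
\newtheorem*{thmA}{Theorem 6.1}
\newtheorem*{thmB}{Theorem 6.2}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\K}{\mathbb K}
\newcommand{\p}{\mathfrak p}
\newcommand{\M}{\mathfrak M_H(G)}
\newcommand{\cS}{\mathcal S}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Coker}{Coker}

\begin{document}

\title[Counterexamples to the $\M$-conjecture]{Kida's formula for positive $\mu$\\ and counterexamples to the $\M$-conjecture}
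\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\M$-conjecture is the finiteness statement underlying non-commutative Iwasawa theory of elliptic curves. We show that it is false for every odd prime $p$. For $p=3$ it fails for infinitely many elliptic curves $E$ over $\Q$ and the extension $\Q(E[3^\infty])/\Q$. As in the proofs of Kida's formula by Iwasawa and Ueki, we compare a $\Z_p$-tower with a cyclic $p$-extension of it through local terms at the branch locus. For suitable branch primes, the rank of a residual Iwasawa module stays constant instead of being multiplied by the degree.
\end{abstract}

\maketitle

\footnotetext[0]{keywords: elliptic curve, Selmer group, Iwasawa theory, $\mu$-invariant, Kida's formula.}

\section{Introduction}

Let $p$ be an odd prime, and let $E$ be an elliptic curve over a number field $F$ with good ordinary reduction at all primes above $p$. A Galois extension $F_\infty/F$ is \emph{admissible} if it contains the cyclotomic $\Z_p$-extension $F_\cyc$, only finitely many primes ramify in it, and $G=\Gal(F_\infty/F)$ is a $p$-adic Lie group with no element of order $p$. Put $H=\Gal(F_\infty/F_\cyc)$. Let $X(E/F_\infty)$ be the Pontryagin dual of the $p^\infty$-Selmer group. A finitely generated $\Z_p[[G]]$-module $X$ belongs to the category $\M$ if $X/X[p^\infty]$ is finitely generated over $\Z_p[[H]]$.

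\begin{conj}
For every admissible $F_\infty/F$, the module $X(E/F_\infty)$ belongs to $\M$.
\end{conj}

Coates, Fukaya, Kato, Sujatha and Venjakob posed this for $F=\Q$, $p\ge5$ and $F_\infty=\Q(E[p^\infty])$ (\cite[Conjecture 5.1]{CFKSV}). They need it to attach a characteristic element to $X(E/F_\infty)$. The general form is in Coates--Sujatha \cite{CS}; see also \cite{Lim}. It is known when $G$ is pro-$p$ and the dual Selmer group over $F_\cyc$ of some isogenous curve is finitely generated over $\Z_p$. Criteria in terms of $\mu$-invariants are given in \cite{CSS}, \cite{CS}, \cite{Lim} and \cite{KMS}. We know of no earlier counterexample.

Our method comes from Kida's formula (\cite{Kida}). Iwasawa \cite{Iwasawa} proved that formula by viewing the Iwasawa module of a degree $p$ extension as a module over the group ring of $\Z/p\Z$ and collecting local terms at the ramified primes. Ueki \cite{Ueki} carried this out for branched $\Z_p$-covers of 3-manifolds. There the behavior of $\mu$ depends on how the branch link decomposes in the tower (\cite[\S5.3]{Ueki}). We make the same comparison when $\mu>0$, and we take branch primes which are finitely, but very highly, decomposed. Their local terms then dominate all others.

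In Section 2, we recall some facts on Iwasawa algebras. In Section 3, we attach an integer $k$ to a partition of the primes above $p$, and we show that complex conjugation can force $k>0$. In Section 4, we compute the local terms and choose the branch primes. In Section 5, we show that $k$ is unchanged in the resulting Kummer extensions, and we deduce a criterion for the conjecture to fail. In Section 6, we construct the curves:

\begin{thmA}
There are infinitely many non-CM elliptic curves $E$ over $\Q$, with distinct $j$-invariants and good ordinary reduction at $p=3$, such that $F_\infty=\Q(E[3^\infty])$ is admissible over $\Q$ and $X(E/F_\infty)\notin\M$.
\end{thmA}

\begin{thmB}
The conjecture also fails in the following cases.
\begin{enumerate}
\item $p=5$, $F=\Q(\mu_5,\sqrt6)$ and $F_\infty=F(E[5^\infty])$, for infinitely many non-CM curves $E/F$.
\item $p$ is any odd prime and $F_\infty=F(\mu_{p^\infty},a^{1/p^\infty})$, for some $F\supset\mu_p$, some $E/F$ and some $a\in F^\times$.
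\item $p=5$ or $7$ and $F=\Q$, for some $E/\Q$ and some admissible $F_\infty\supset\Q(E[p^\infty])$.
\end{enumerate}
In {\rm(1)} and {\rm(2)}, $X(E/F_\infty)$ is a torsion $\Z_p[[G]]$-module with $\mu$-invariant zero.
\end{thmB}

We do not decide the special case $F=\Q$, $p\geq5$, $F_\infty=\Q(E[p^\infty])$, nor the case of commutative $G$.

\section{Iwasawa algebras and $\Lambda$-modules}

We write $\Lambda(G)=\Z_p[[G]]$ and $\Omega(G)=\Fp[[G]]$. Let $\Gamma=\Gal(\Q_\cyc/\Q)$, and identify $\Omega(\Gamma)=\Fp[[T]]$ by sending a topological generator to $1+T$. Put $\K=\Fp((T))$. Let $\kappa:G_\Q\to\Gamma\subset\K^\times$ be the tautological character, and let $\iota$ be the involution of $\K$ with $\iota(1+T)=(1+T)^{-1}$.

Membership in $\M$ passes to quotients. It is unaffected by replacing $G$ with an open subgroup. In the rest of this section, $G$ is a torsion-free pro-$p$ $p$-adic Lie group with $G/H=\Gamma$.

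\begin{lem}[{\cite{AB}, \cite[\S2]{CFKSV}}]\label{ore}
The rings $\Lambda(G)$ and $\Omega(G)$ are Noetherian domains. The set $\cS$ of elements of $\Lambda(G)$ with non-zero image in $\Omega(\Gamma)$ is a left and right Ore set. A finitely generated $\Lambda(G)$-module $X$ is finitely generated over $\Lambda(H)$ if and only if $X_\cS=0$.
\end{lem}

Thus $R=\Lambda(G)_\cS$ and $R/p=\Omega(G)_\cS$ are local rings with residue field $\K$. The following inequality is standard.

\begin{lem}\label{rank}
Let $M$ be a finitely generated $\Omega(G)$-module, and let $U<G$ be an open subgroup which maps onto $\Gamma$. Then
\[ (G:U)\rank_{\Omega(G)}M\le\rank_{\Omega(\Gamma)}M_{H\cap U}. \]
\end{lem}

\begin{proof}
The left side is $\rank_{\Omega(U)}M$. By Nakayama's lemma, the right side is the minimal number of generators of the localization of $M$ over the local ring $\Omega(U)_\cS$.
\end{proof}

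\section{Selmer complexes of $\Z_p$-fields}

Throughout Sections 3--5, we assume $\mu_p\subset F$ and $F\cap\Q_\cyc=\Q$, and we fix an isomorphism $\mu_p\cong\Fp$. The letter $S$ denotes a finite set of primes which contains those above $p$ and those ramified in the objects under discussion. We write $G_S=\Gal(F_S/F)$, where $F_S$ is the maximal extension unramified outside $S$.

\subsection{Selmer complexes}
Given a representation $V$ of $G_S$ and $G_{F_v}$-stable submodules $V_v^+$ for $v\mid p$, put
\[ C(V)=\mathrm{Cone}\Big(C^\bullet(G_S,V)\to\bigoplus_{v\mid p}C^\bullet(F_v,V/V_v^+)\Big)[-1], \]
using continuous cochains. For $T_pE$ and $E[p]$, the submodules are the kernels of reduction. If $W$ is one of $T_pE$, $E[p]$, $\Fp$ and $A$ is a $\Lambda(G)$-algebra, we write $C(W,A)=C(A\otimes W)$, where $G_S$ acts on $A$ through $G$.

\begin{prop}\label{complex}
Let $F_\infty/F$ be admissible and pro-$p$.
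\begin{enumerate}
\item $C(T_pE,\Lambda(G))$ is a perfect complex over $\Lambda(G)$. For $W=E[p]$ or $\Fp$, the complex $C(W,\Omega(G))$ is perfect over $\Omega(G)$. Their formation commutes with derived base change to quotient rings.
\item $X(E/F_\infty)_\cS\cong H^2(C(T_pE,\Lambda(G)))_\cS$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) is \cite[Proposition 1.6.5]{FK}, applied to $G_S$ and to the local Galois groups.

(2) Let $D_v$ be $E[p^\infty]$ modulo the kernel of reduction for $v\mid p$, and let $D_v=E[p^\infty]$ for the other $v\in S$. Apply Poitou--Tate duality (\cite[Theorem 6.3.4]{Nek}) at finite layers and pass to the limit. It shows that the Pontryagin dual of $H^2$ is an extension of
\[ \mathrm{Ker}\Big(H^1(F_S/F_\infty,E[p^\infty])\to\prod_{v\in S}\prod_{w\mid v}H^1(F_{\infty,w},D_v)\Big) \]
by a quotient of the sum over $v\in S$ of the semi-local groups $H^0(F_\infty\otimes F_v,D_v)$. The displayed kernel is the Selmer group, by \cite{CG}. The duals of the $H^0$ terms are finitely generated over $\Lambda(H)$, since every $v$ is finitely decomposed in $F_\cyc$. Now use Lemma \ref{ore}.
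\end{proof}

\subsection{Balanced sets of primes}
Let $\Sigma\sqcup\Sigma'$ be a partition of the primes above $p$. We call $\Sigma$ \emph{balanced} if $\sum_{v\in\Sigma}[F_v:\Q_p]=[F:\Q]/2$. Let $C_\Sigma(V)$ be the complex with $V_v^+=V$ for $v\in\Sigma$ and $V_v^+=0$ for $v\in\Sigma'$, and let $H^i_\Sigma(V)$ be its cohomology.

Let $V=\K(\kappa^{\pm1})\otimes N$, where $N$ is a finite successive extension of trivial modules $\Fp$. The character $\kappa$ has infinite order on the decomposition group of every finite prime. Hence $H^0(F_v,V)=0$, and $H^2(F_v,V)=0$ by local duality. By the Euler characteristic formula, $H^1(F_v,V)$ has dimension $[F_v:\Q_p]\dim N$ for $v\mid p$ and vanishes for $v\nmid p$. So $H^i_\Sigma(V)=0$ for $i\neq1,2$. The space $H^1_\Sigma(V)$ consists of the global classes which are trivial at $\Sigma'$, and it does not depend on $S$.

\begin{lem}\label{dims}
Suppose that $\Sigma$ is balanced and $N$ is self-dual. Then the spaces $H^i_\Sigma(V)$ and $H^i_{\Sigma'}(V)$, for $i=1,2$ and $V=\K(\kappa^{\pm1})\otimes N$, all have the same dimension.
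\end{lem}

\begin{proof}
The global Euler characteristic formula gives
\[ \dim H^1(G_S,V)-\dim H^2(G_S,V)=\tfrac12[F:\Q]\dim N. \]
This is also the total dimension of the local $H^1$ at $\Sigma'$. Hence $\dim H^1_\Sigma=\dim H^2_\Sigma$, and likewise for $\Sigma'$. By Poitou--Tate duality, $H^2_\Sigma(V)$ is dual to $H^1_{\Sigma'}(V^*)$. Finally, $\iota$ exchanges $\kappa$ and $\kappa^{-1}$ semilinearly.
\end{proof}

For balanced $\Sigma$, we put
\[ k=k(F,\Sigma)=\dim_\K H^1_\Sigma(\K(\kappa)). \]
By Lemma \ref{dims}, it will not matter whether $G$ acts on its group rings by $g$ or by $g^{-1}$.

\subsection{A source of positive $\mu$}
The idea that the archimedean primes can force $\mu>0$ is due to Greenberg (\cite[\S5]{Gr}). Drinen \cite{Dr} found that over number fields $\mu$ may be positive on a whole isogeny class. We use the following version of this phenomenon.

\begin{prop}\label{source}
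Let $F_0$ be a real quadratic field in which $p=\p\p'$ splits, and put $F_1=F_0(\mu_p)$. For $F\supset F_1$, let $\Sigma$ be the set of primes above $\p$. Then $\Sigma$ is balanced and $k\ge(p-1)/2$. If $F=F_1$, then $k=(p-1)/2$,
\[ H^1(G_S,\K(\kappa))=H^1_\Sigma(\K(\kappa))\oplus H^1_{\Sigma'}(\K(\kappa)), \]
and complex conjugation acts on this space by $-1$.
\end{prop}

\begin{proof}
Clearly $\Sigma$ is balanced. Suppose $F=F_1$. Take $S$ stable under complex conjugation. The theorem of Ferrero--Washington \cite{FW} bounds the $p$-ranks of the class groups in $F_\cyc/F$. By the Kummer sequence, $H^2(G_S,\Omega(\Gamma))$ is then finite, so $H^2(G_S,\K(\kappa^{\pm1}))=0$.

Apply the Euler characteristic formula over the totally real field $F^+$, which has degree $p-1$. It shows that $H^1(G_S,\K(\kappa))$ has plus part $0$ and minus part of dimension $p-1$. The unique prime in $\Sigma'$ is fixed by complex conjugation, and the minus part of its local $H^1$ has dimension $(p-1)/2$. Hence $k\ge(p-1)/2$.

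The intersection $H^1_\Sigma\cap H^1_{\Sigma'}$ consists of everywhere locally trivial classes. It is dual to a subspace of $H^2(G_S,\K(\kappa^{-1}))=0$. Both spaces have dimension $k$, so we obtain the equality and the decomposition.

For general $F$, restriction from $F_1$ to $F$ is injective on $H^1$, because $\K(\kappa)$ has no invariants over any number field.
\end{proof}

\section{Extensions of degree $p$}

In this section $\Sigma$ is balanced and $k\ge1$. For $a\in F^\times$, let $\chi_a:G_F\to\Fp$ be the Kummer character. Let $N_a$ be the module $\Fp[Y]/(Y^2)$ on which $g$ acts by $1+\chi_a(g)Y$. It is self-dual.

\begin{dfn}
We call $a$ \emph{non-degenerate} if $F(a^{1/p})/F$ is ramified at some prime not above $p$, and $\dim H^1_\Sigma(\K(\kappa)\otimes N_a)=k$.
\end{dfn}

\subsection{Local terms at the branch primes}
The obstruction below is a height pairing in the style of Mazur--Tate \cite{MT} and Nekov\'a\v r \cite[Chapter 11]{Nek}. We derive what we need directly.

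Fix a finite set $S_0$, containing the primes above $p$, such that the $S_0$-class group of $F$ has order prime to $p$. Fix cocycles $x_1,\dots,x_k$ and $y_1,\dots,y_k$ on $G_{S_0}$ which represent bases of $H^1_\Sigma(\K(\kappa))$ and $H^1_{\Sigma'}(\K(\kappa^{-1}))$. For $v\notin S_0$, let $\Fr_v\in G_{S_0}$ be any Frobenius element at $v$.

\begin{prop}\label{height}
For each $a\in F^\times$ there is a matrix $h(a)\in M_k(\K)$ with the following properties.
\begin{enumerate}
\item If $h(a)$ is invertible, then $\dim H^1_\Sigma(\K(\kappa)\otimes N_a)=k$.
\item We have
\[ h(a)_{ij}=\sum_{v\notin S_0}v(a)\,\frac{x_i(\Fr_v)\,y_j(\Fr_v)}{\kappa(\Fr_v)-1}+O(1), \]
where $O(1)$ is $T$-adically bounded independently of $a$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x=x_i$ and $y=y_j$. The class of $x\cup y$ in $H^2(G_{S_0},\K)=H^2(G_{S_0},\mu_p)\otimes\K$ is locally trivial, since $y$ is trivial at $\Sigma$ and $x$ is trivial at every other prime. By the choice of $S_0$ and Kummer theory, this class vanishes. Choose a continuous cochain $z$ with $dz=x\cup y$.

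For each finite prime $v$, define a homomorphism $f_v:G_{F_v}\to\K$ as follows.
\begin{itemize}
\item If $v\notin\Sigma$, then $x=d\xi$ locally for a unique $\xi\in\K$. Put $f_v=\xi\cup y-z$.
\item If $v\in\Sigma$, then $y=d\eta$ locally for a unique $\eta\in\K$. Put $f_v=-x\cup\eta-z$.
\end{itemize}
In both cases $df_v=0$. With $\mathrm{rec}_v$ the local reciprocity map, put
\[ h(a)_{ij}=\sum_v f_v(\mathrm{rec}_v(a)). \]
For $v\notin S_0$, the homomorphism $f_v$ is unramified and $\xi=x(\Fr_v)/(\kappa(\Fr_v)-1)$. The cochain $z$ and the finitely many $f_v$ with $v\in S_0$ are continuous on compact groups, hence bounded. As the absolute value is non-archimedean and $v(a)$ acts through $\Fp$, we obtain (2).

We extend $z$ and $f_v$ linearly in $x$. Suppose that a linear combination $x$ of the $x_i$ lifts to $H^1_\Sigma(\K(\kappa)\otimes N_a)$. Take $S\supset S_0$ containing the primes with $v(a)\ne0$. The lift is a cocycle $x+wY$ on $G_S$, so $dw=-\chi_a\cup x$. It follows that
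\[ c=w\cup y-\chi_a\cup z \]
is a $2$-cocycle with values in $\K$.

At $v\in S\setminus\Sigma$ the lift is a coboundary, so $w=d\xi'+\chi_a\cup\xi$ for some $\xi'$. Then $c$ is locally cohomologous to $\chi_a\cup f_v$. At $v\in\Sigma$, we have $w\cup y=dw\cup\eta-d(w\cup\eta)$, and the same conclusion holds. Up to a sign independent of $v$, the local invariant of $\chi_a\cup f_v$ is $f_v(\mathrm{rec}_v(a))$. The local invariants of $c$ add up to zero.

This holds for every $y=y_j$. If $h(a)$ is invertible, we conclude that $x=0$. Now (1) follows from the exact sequence
\[ 0\to H^1_\Sigma(\K(\kappa))\to H^1_\Sigma(\K(\kappa)\otimes N_a)\to H^1_\Sigma(\K(\kappa)). \qedhere \]
\end{proof}

\subsection{The choice of branch primes}
The denominator in Proposition \ref{height} is small when $v$ splits in a high layer of $F_\cyc$. We exploit this with Chebotarev's theorem. Auxiliary primes were used to control Iwasawa modules of $p$-extensions by Ozaki \cite{Oz}, for a different purpose.

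Put $J=\Gal(F_{S_0}/F_\cyc)$. A cocycle $x$ with values in $\K(\kappa)$ restricts to a homomorphism on $J$, and $x(g\sigma g^{-1})=\kappa(g)x(\sigma)$ for $g\in G_{S_0}$ and $\sigma\in J$. Restriction to $J$ is injective on cohomology, since $H^1(\Gamma,\K(\kappa))=0$. Hence:
\begin{quote}
$(*)$ \ Any $r$ linearly independent classes map $J$ onto an $\Fp[[T]]$-lattice in $\K^r$.
\end{quote}
Fix $\gamma\in G_{S_0}$ with $\kappa(\gamma)\ne1$. Then $\gamma^{n!}\to1$, and $\varepsilon_n=\kappa(\gamma^{n!})-1$ is non-zero and tends to $0$.

\begin{prop}\label{choice}
Let $a_0\in F^\times$ and $m\geq1$. There is a non-degenerate $a$ with $a/a_0\equiv1\bmod p^m$. We can require that $v(a)=1$ for some prime $v$ of arbitrarily large residue characteristic.
\end{prop}

\begin{proof}
Enlarge $S_0$ so that $a_0$ is an $S_0$-unit. Let $J'<J$ be the open subgroup fixing the ray class field of $F$ modulo $p^m$. It is normal in $G_{S_0}$. The map
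\[ \sigma\mapsto\big((x_i(\sigma))_i,\ (\iota y_j(\sigma))_j\big) \]
sends $J'$ onto an $\Fp[[T]]$-submodule of $\K^k\oplus\K^k$. By $(*)$, each of its two projections spans $\K^k$. Since $\Fp[[T]]$ is infinite, this submodule is Zariski dense in its span. So there are $\sigma_1,\dots,\sigma_k\in J'$ such that both matrices $(x_i(\sigma_l))$ and $(y_j(\sigma_l))$ are invertible.

For large $n$, choose distinct primes $v_1,\dots,v_k\notin S_0$ with $\Fr_{v_l}$ close to $\gamma^{n!}\sigma_l$. We take them so close that, as $n\to\infty$,
\[ \Fr_{v_l}\to\sigma_l,\qquad (\kappa(\Fr_{v_l})-1)/\varepsilon_n\to1. \]
Any finite set of primes can be avoided. For large $n$ the $v_l$ split in the ray class field, so $v_l=(\pi_l)$ with $\pi_l\equiv1\bmod p^m$. Put $a=a_0\pi_1\cdots\pi_k$. By Proposition \ref{height} (2),
\[ \varepsilon_nh(a)\to\Big(\sum_l x_i(\sigma_l)y_j(\sigma_l)\Big)_{ij}. \]
The limit is a product of two invertible matrices. Hence $h(a)$ is invertible for large $n$.
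\end{proof}

For curves over $\Q$, the branch primes come in conjugate families, and we need a variant.

\begin{prop}\label{choice3}
In Proposition \ref{source}, take $p=3$, $F_0=\Q(\sqrt{13})$ and $F=F_1$. Let $\tau$ generate $\Gal(F/\Q(\mu_3))$, and let $a_0\in F^\times$. Then there are prime elements $\pi$ of $F_0$, of arbitrarily large residue characteristic and split over $\Q$, such that $a=a_0\pi/\tau\pi$ is non-degenerate.
\end{prop}

\begin{proof}
Take $S_0$ stable under $G_\Q$ and such that $a_0$ is an $S_0$-unit. Here $k=1$. Let $x$ span $H^1_\Sigma(\K(\kappa))$. For $g\in G_\Q$, put $x^g(\sigma)=\kappa(g)^{-1}x(g\sigma g^{-1})$, and define $y^g$ similarly with $\kappa^{-1}$. The restrictions of $x^g$ and $y^g$ to $J$ depend only on the image of $g$ in $\Gal(F/\Q)=\{1,c,\tau,c\tau\}$, where $c$ is complex conjugation.

The class $x'=x^\tau$ spans $H^1_{\Sigma'}(\K(\kappa))$, so we may take $y=\iota x'$. By Proposition \ref{source}, $x$ and $x'$ are linearly independent, and on $J$ we have
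\[ x^c=-x,\qquad y^c=-y,\qquad y^\tau=\iota x. \]
By $(*)$, there are $r\ge0$ and $\sigma\in J$ with $x(\sigma)=T^r(1+T)$ and $x'(\sigma)=T^r$.

Apply Chebotarev's theorem to $\Gal(F_{S_0}/\Q)$. As in the previous proof, we obtain a prime $v$ of $F$, completely split over $\Q$, with $\Fr_v$ close to $\gamma^{n!}\sigma$. The field $F_0$ has class number one, so $v\cap F_0=(\pi)$ for some $\pi$. Outside $S_0$, the element $a$ has valuation $1$ at $v$ and $cv$, valuation $-1$ at $\tau v$ and $c\tau v$, and valuation $0$ elsewhere. The Frobenius elements at these four primes are the conjugates of $\Fr_v$, and $\kappa$ takes the same value on all of them. Therefore
\begin{align*}
\varepsilon_nh(a)&\to2\big(x(\sigma)\,\iota x'(\sigma)-x'(\sigma)\,\iota x(\sigma)\big)\\
&=2\,T^r\iota(T^r)\big((1+T)-(1+T)^{-1}\big)\neq0. \qedhere
\end{align*}
\end{proof}

\section{Kida's formula for positive $\mu$}

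The formulas of Kida \cite{Kida}, Hachimori--Matsuno \cite{HM} and Ueki \cite[Theorem 7.1]{Ueki} assume $\mu=0$. In each of them, the main term upstairs is the invariant downstairs multiplied by the degree. For the rank $k$, the factor can be $1$ instead.

\begin{thm}\label{kida}
Let $\Sigma$ be balanced with $k\ge1$, and let $a$ be non-degenerate. Let $F_\infty/F$ be an admissible pro-$p$ extension containing $a^{1/p^j}$, where $j\geq1$. Put $H_j=\Gal(F_\infty/F_\cyc(a^{1/p^j}))$. Let $M$ be $H^2_\Sigma(\Omega(G))$ or $H^2_{\Sigma'}(\Omega(G))$. Then
\[ \rank_{\Omega(\Gamma)}M_{H_j}=k. \]
If $p^j>k$, then $M$ is a torsion $\Omega(G)$-module.
\end{thm}

\begin{proof}
By Lemma \ref{dims}, it suffices to treat $\Sigma$. Since $F(a^{1/p})/F$ is ramified outside $p$, the element $a$ is not a $p$-th power in $F_\cyc$. So $U=\Gal(F_\infty/F(a^{1/p^j}))$ has index $p^j$, maps onto $\Gamma$, and satisfies $H\cap U=H_j$. We have $G/H_j=\langle h\rangle\rtimes\Gamma$, where $h$ has order $p^j$ and $\Gamma$ acts by the cyclotomic character, which is trivial modulo $p$. Put $Y=h-1$. Then $Y$ generates a nilpotent two-sided ideal of $\Omega(G/H_j)$, and it commutes with $\Gamma$ modulo $Y^2$.

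The localization of $C_\Sigma(\Omega(G))$ at $\cS$ is a perfect complex over the local ring $R/p$. Its reduction to $\K$ has cohomology only in degrees $1$ and $2$. So its minimal model consists of two free modules in these degrees, and $H^2$ commutes with base change. Put $M'=M_{H_j}$. We obtain
\begin{align*}
\rank_{\Omega(\Gamma)}M'/YM'&=\dim H^2_\Sigma(\K(\kappa))=k,\\
\rank_{\Omega(\Gamma)}M'/Y^2M'&=\dim H^2_\Sigma(\K(\kappa)\otimes N_a)=k.
\end{align*}
Thus $YM'/Y^2M'$ is torsion over $\Omega(\Gamma)$. Multiplication by $Y$ maps $Y^iM'/Y^{i+1}M'$ onto the next graded piece, and this map is $\Omega(\Gamma)$-linear. So all the later pieces are torsion, and $M'$ has rank $k$.

Lemma \ref{rank} now gives $\rank_{\Omega(G)}M\le k/p^j$. The left side is an integer, so it vanishes when $p^j>k$.
\end{proof}

\begin{dfn}
Let $P\in E(F)$ have order $p$. The pair $(E,P)$ has \emph{type $\Sigma$} if $E$ has potentially good ordinary reduction at every $v\mid p$, and $P$ lies in the kernel of this reduction exactly when $v\in\Sigma$.
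\end{dfn}

Such a curve has good reduction at every $v\mid p$. Indeed, inertia acts on the ordinary special fiber $\widetilde E$ through a finite group of automorphisms. This group embeds in $\mathrm{Aut}(T_p\widetilde E)=\Z_p^\times$, so it acts faithfully on the $p$-torsion points of $\widetilde E$. But the Galois action on $E[p]$ is unipotent, because $\mu_p\subset F$.

\begin{thm}\label{criterion}
Let $\Sigma$ be balanced with $k\geq1$, and let $(E,P)$ have type $\Sigma$. Let $a$ be non-degenerate, let $p^j>k$, and let $F_\infty/F$ be an admissible pro-$p$ extension containing $a^{1/p^j}$. Then $X=X(E/F_\infty)$ is $\Lambda(G)$-torsion with $\mu$-invariant zero, and $X\notin\M$.
\end{thm}

\begin{proof}
Both $\langle P\rangle$ and $E[p]/\langle P\rangle$ are isomorphic to $\Fp$. For $v\in\Sigma$, the kernel of reduction in $E[p]$ is $\langle P\rangle$. For $v\in\Sigma'$, it maps isomorphically onto $E[p]/\langle P\rangle$. So for $A=\Omega(G)$ and for $A=\K$, there is an exact triangle
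\[ C_\Sigma(A)\to C(E[p],A)\to C_{\Sigma'}(A). \]

Take $A=\K$. The middle complex has cohomology only in degrees $1$ and $2$, of the same dimension $m$. We have $m\ge k\ge1$, since $H^0_{\Sigma'}=0$. By Proposition \ref{complex}, the minimal model of $C(T_pE,\Lambda(G))_\cS$ is a map
\[ \alpha:R^m\to R^m \]
with entries in the maximal ideal, and $X_\cS\cong\Coker\alpha$. In particular $X_\cS\neq0$.

Take $A=\Omega(G)$. By Theorem \ref{kida} and the triangle, the cokernel of $\alpha\bmod p$ is torsion over $R/p$. So $X/pX$ is a torsion $\Omega(G)$-module, which gives the first assertion. Moreover, $\alpha\bmod p$ is a square matrix of full rank over an Ore domain, so it is injective.

It follows that $X_\cS$ has no $p$-torsion. Indeed, if $pu=\alpha(u')$, then $u'=pu''$ for some $u''$, and hence $u=\alpha(u'')$. Therefore $(X/X[p^\infty])_\cS=X_\cS\ne0$. By Lemma \ref{ore}, $X/X[p^\infty]$ is not finitely generated over $\Lambda(H)$.
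\end{proof}

\section{Counterexamples to the $\M$-conjecture}

\subsection{Main theorems and example}

\begin{thm}\label{main3}
There are infinitely many non-CM elliptic curves $E$ over $\Q$, with distinct $j$-invariants and good ordinary reduction at $p=3$, such that $F_\infty=\Q(E[3^\infty])$ is admissible over $\Q$ and $X(E/F_\infty)\notin\M$.
\end{thm}

\begin{thm}\label{mainp}
The conjecture also fails in the following cases.
\begin{enumerate}
\item $p=5$, $F=\Q(\mu_5,\sqrt6)$ and $F_\infty=F(E[5^\infty])$, for infinitely many non-CM curves $E/F$.
\item $p$ is any odd prime and $F_\infty=F(\mu_{p^\infty},a^{1/p^\infty})$, for some $F\supset\mu_p$, some $E/F$ and some $a\in F^\times$.
\item $p=5$ or $7$ and $F=\Q$, for some $E/\Q$ and some admissible $F_\infty\supset\Q(E[p^\infty])$.
\end{enumerate}
In {\rm(1)} and {\rm(2)}, $X(E/F_\infty)$ is a torsion $\Z_p[[G]]$-module with $\mu$-invariant zero.
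\end{thm}

\begin{exa}\label{family}
The curves of Theorem \ref{main3} lie in the following family. Let $\pi$ be a prime element of $\Q(\sqrt{13})$ not dividing $3$, and put
\[ s=\frac{(4+\sqrt{13})^2}{4-\sqrt{13}}\cdot\frac{\pi}{\tau\pi},\qquad u=s+\frac3s,\qquad j=\frac{27u^3(u+4)^3}{(u+3)^3}. \]
Since $s\cdot\tau s=3$, both $u$ and $j$ are rational. We take
\[ E:\ y^2+xy=x^3-\frac{36}{j-1728}\,x-\frac1{j-1728}, \]
which has invariant $j$ and discriminant $j^2/(j-1728)^3$.
\end{exa}

The next lemma is a standard fact from descent. It locates Kummer extensions inside division fields.

\begin{lem}\label{kummer}
Let $E/F$ be in Weierstrass form, and let $P\in E(F)$ have order $p$. Let $f\in F(E)$ have divisor $p(P)-p(O)$ and leading coefficient $\pm1$ in the parameter $-x/y$ at $O$. Then $F(E[p^2])$ contains a $p$-th root of $f(-P)$.
\end{lem}

\begin{proof}
The divisor $[p]^*((P)-(O))$ is principal, and the leading coefficient $\pm p^{-p}$ of $f\circ[p]$ is a $p$-th power. So $f\circ[p]=g^p$ with $g\in F(E)$. Evaluate at a point $Q$ with $pQ=-P$.
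\end{proof}

\subsection{Proof for the $3$-division tower over $\Q$}

\begin{proof}[Proof of Theorem \ref{main3}]
Put $F_0=\Q(\sqrt{13})$, $F_1=F_0(\mu_3)$, $\p=(4-\sqrt{13})$ and $\p'=(4+\sqrt{13})$. We use the notation of Example \ref{family}. By Proposition \ref{choice3}, we may choose $\pi$ so that $3s$ is non-degenerate over $F_1$.

We have $v_\p(s)=-1$ and $v_{\p'}(s)=2$. Hence $v_3(u)=-1$ and $j$ is a $3$-adic unit, so $E$ has good ordinary reduction at $3$. The invariant $j$ has a pole at $\pi$, whose residue characteristic can be arbitrarily large. Thus $E$ has no CM, and we obtain infinitely many values of $j$.

Since $j$ is a cube, so is the discriminant of $E$. Therefore $\Gal(\Q(E[3])/\Q)$ has order prime to $3$. The kernel of $\GL_2(\Z_3)\to\GL_2(\mathbb F_3)$ is torsion-free, so $F_\infty=\Q(E[3^\infty])$ is admissible.

Put $\lambda=1+s$, and consider the curve
\[ B:\ y^2+3\lambda xy+(\lambda^3-1)y=x^3 \]
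over $F_0$, with the point $P=(0,0)$ of order $3$. Its invariant is $27\lambda^3(\lambda^3+8)^3/(\lambda^3-1)^3$. This equals $j$, because
\[ \lambda(\lambda^3+8)=s^2u(u+4),\qquad \lambda^3-1=s^2(u+3). \]
As $j\neq0,1728$, the curve $B$ is the twist of $E$ by a character $\varphi$ of $G_{F_0}$ with $\varphi^2=1$.

We determine the type of $(B,P)$. A curve $y^2+a_1xy+a_3y=x^3$ has discriminant $a_3^3(a_1^3-27a_3)$, and $\delta=a_1^3/a_3-27$ is an invariant of the curve with its point $(0,0)$. If the point has non-zero reduction on a good model, then that model can be put in this form, and $\delta$ is a unit. Conversely, if $\delta$ is a unit, then rescaling to $a_3=1$ gives a good model on which the point has non-zero reduction. For $B$ we have $\delta=27/(\lambda^3-1)$, so $v_\p(\delta)=6$ and $v_{\p'}(\delta)=0$. Hence over $F_1$ the pair $(B,P)$ has type $\Sigma$, where $\Sigma$ consists of the prime above $\p$.

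The line of $E[3]$ corresponding to $\langle P\rangle$ is stable under $G_{F_0}$. It is not stable under $G_\Q$, since it behaves differently at $\p$ and $\p'$. Therefore $F_0\subset\Q(E[3])$. The group $G_{F_0}$ acts on $E[3]$ by the sum of $\varphi$ and its product with the mod $3$ cyclotomic character. So $\Q(E[3])$ is the extension of $F_1$ cut out by $\varphi$, and $B\cong E$ over it. Put $F'_\infty=F_1(B[3^\infty])$. Then $F_\infty/F'_\infty$ has degree at most $2$, and $F'_\infty/F_1$ is admissible and pro-$3$.

Apply Lemma \ref{kummer} to $B$ and $f=y$. It shows that $F_\infty$ contains a cube root of
\[ b=\lambda^3-1=s(s^2+3s+3). \]
Since $F_\infty$ is Galois over $\Q$, it also contains a cube root of $\tau b=9(s^2+3s+3)/s^3$. Now $b/\tau b=3s\cdot(s/3)^3$. Thus the cubic extension $F_1((3s)^{1/3})$ lies in $F_\infty$, and hence in $F'_\infty$.

We have $k=1<3$. By Theorem \ref{criterion}, the conjecture fails for $X(B/F'_\infty)$. This module is a quotient of $X(B/F_\infty)$, since $[F_\infty:F'_\infty]$ is prime to $3$. Finally, $X(B/F_\infty)\cong X(E/F_\infty)$ as modules over $\Gal(F_\infty/\Q(E[3]))$. Hence $X(E/F_\infty)\notin\M$.
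\end{proof}

\subsection{Proof for the other primes}
At a prime $v\mid p$, having potentially good ordinary reduction with $P$ inside the kernel of reduction is an open condition on $(E,P)$ in the $v$-adic topology. The same holds with $P$ outside the kernel.

\begin{proof}[Proof of Theorem \ref{mainp}]
(1) The prime $5$ splits in $F_0=\Q(\sqrt6)$. Take $\Sigma$ as in Proposition \ref{source}, so that $k=2<5$. Elliptic curves with a point of order $5$ are parametrized by
\[ E_t:\ y^2+(1-t)xy-ty=x^3-tx^2,\qquad P=(0,0), \]
with discriminant $t^5(t^2-11t-1)$.

Both local types occur over $\Q_5(\mu_5)$. The curve $E_1$ has good reduction and $P$ has non-zero reduction, so the reduction is ordinary. On $E_1/\langle P\rangle$, the subgroup $E_1[5]/\langle P\rangle\cong\mu_5$ is the kernel of reduction. By weak approximation, there are $a_0\in F^\times$ and $m$ such that $(E_t,P)$ has type $\Sigma$ whenever $t/a_0\equiv1\bmod5^m$.

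By Proposition \ref{choice}, we may take such a $t$ non-degenerate, with $v(t)=1$ at a prime $v$ of arbitrarily large residue characteristic. Then $j(E_t)$ has a pole at $v$, so we obtain infinitely many non-CM curves. The group $\Gal(F(E_t[5^\infty])/F)$ is pro-$5$, and $\GL_2(\Z_5)$ has no element of order $5$.

Near $P$ we have $y=x^2-x^3+x^4+\cdots$. So $f=xy+y-x^2$ has divisor $5(P)-5(O)$, and $f(-P)=f(0,t)=t$. By Lemma \ref{kummer}, $t^{1/5}\in F(E_t[25])$. Now Theorem \ref{criterion} applies with $j=1$.

(2) We use Moret-Bailly's theorem \cite{MB} in the form of \cite[Proposition 2.1]{HSBT}. Let $Z$ be a smooth geometrically connected variety over a number field $K$. For finitely many finite places $v$, let $U_v\subset Z(\overline{K_v})$ be a non-empty Galois-stable open set. Then $Z$ has a point over some finite extension $F/K$ which lies in $U_v$ at every place above each $v$. Moreover, $F$ can be taken linearly disjoint from a given finite Galois extension of $K$.

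Let $K=F_1$ be as in Proposition \ref{source}, and let $Z=Y_1(p^2)$. At $v\mid p$, let $U_v$ be the set of ordinary pairs $(E,Q)$ such that $pQ$ lies in the kernel of reduction if $v\mid\p$, and does not if $v\mid\p'$. We take $F$ disjoint from the first layer of $K_\cyc$. We obtain a pair $(E,pQ)$ of type $\Sigma$ over $F$, with $F\cap\Q_\cyc=\Q$ and $k\ge1$. Choose a non-degenerate $a$ by Proposition \ref{choice}. The extension $F(\mu_{p^\infty},a^{1/p^\infty})/F$ is admissible and pro-$p$, so Theorem \ref{criterion} applies with $j$ large.

(3) Let $X_s(p)$ be the modular curve classifying ordered pairs of distinct lines in $E[p]$, and let $X_s^+(p)$ be its quotient classifying unordered pairs. For $p=5,7$ we have $X_s^+(p)\cong\mathbb P^1_\Q$ (see \cite{Zy}).

The curve $X_s(p)$ has real points with $j\neq0,1728,\infty$, given by the eigenlines of complex conjugation. It also has a $\Q_p$-point whose first line is the kernel of reduction, given by the canonical lift of an ordinary curve over $\Fp$ with $j\ne0,1728$. By Hilbert's irreducibility theorem with weak approximation, there is a rational point of $X_s^+(p)$ close to the images of these two points, whose fiber in $X_s(p)$ is defined over a quadratic field $F_0$. Then $F_0$ is real and $p$ splits in it.

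This point gives a curve $E/\Q$ with two lines in $E[p]$ which are defined over $F_0$ and conjugate over $\Q$. After a quadratic twist, $E$ has good ordinary reduction at $p$. One of the lines is the kernel of reduction at a prime $\p$ of $F_0$. By conjugation, the other is the kernel of reduction at $\p'$.

The field $F=\Q(E[p])$ contains $F_0(\mu_p)$ and has degree prime to $p$. If $P$ generates the first line, then $(E,P)$ has type $\Sigma$ over $F$, and $k\geq1$ by Proposition \ref{source}. Choose a non-degenerate $a\in F^\times$. Let $F_\infty$ be generated over $\Q(E[p^\infty])$ by all $p$-power roots of all conjugates of $a$. The group $\Gal(F_\infty/F)$ embeds in a product of torsion-free pro-$p$ Lie groups. So $F_\infty$ is admissible over both $F$ and $\Q$, and Theorem \ref{criterion} completes the proof.
\end{proof}

\end{document}
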